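# The maximum of the dimer height function, and Coulomb's law for arbitrary holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the liquid Gibbs measures on lozenge and domino tilings of the plane, we prove that the maximum of the centred height function over a disc of radius $N$ is $(\sqrt2/\pi+o(1))\log N$. The main step is an asymptotic formula, with exact constants, for all real exponential moments of the height at any number of points. The same argument proves Ciucu's electrostatic conjecture for holes of arbitrary shape and charge. The method develops Ciucu's idea of isolating a charged defect by sending neutralising charges to infinity.

## 1. Introduction

### 1.1 The model

Fix weights $k_1,k_2,k_3>0$ and $k_4\ge0$, each smaller than the sum of the other three. The polynomial
$$P(\zeta,\xi)=k_1+k_2\zeta+k_3\xi-k_4\zeta\xi$$
has two conjugate zeros on the unit torus. Let $(\zeta_0,\xi_0)$ be the one with $\zeta_0=e^{i\theta}$, $0<\theta<\pi$. Put $\tau=-\zeta_0P_\zeta/(\xi_0P_\xi)$, evaluated at this zero. Then $\operatorname{Im}\tau>0$, and we set $\Lambda=\mathbb Z+\tau\mathbb Z$.

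For $z\in\Lambda$, draw a black vertex $b_z$ at $z$ and a white vertex $w_z$ at $z+(1+\tau)/3$. The Kasteleyn matrix $K$ has entries $k_1,k_2,k_3,-k_4$ between $w_z$ and $b_z,b_{z+1},b_{z+\tau},b_{z+1+\tau}$. Its graph is the honeycomb lattice if $k_4=0$, and the square lattice otherwise. Uniform lozenge tilings have weights $(1,1,1,0)$ and $\tau=e^{i\pi/3}$. Uniform domino tilings have weights $(1,1,1,1)$ and $\tau=i$.

Let $K^{-1}(b_{z+x+\tau y},w_z)$ be the mean of $\zeta^x\xi^y/P$ over the unit torus. The Gibbs measure on perfect matchings $M$ is given by [Ke1, KOS]
$$\mathbb P(w_1b_1,\dots,w_mb_m\in M)=\prod_iK(w_i,b_i)\,\det\big(K^{-1}(b_i,w_j)\big).\tag{1}$$

Write $p_e=\mathbb P(e\in M)$. The centred height function $h$ is defined on faces up to a constant. It increases by $1_{e\in M}-p_e$ when we cross $e$ with its black end on the right. For $a\in\Lambda$, "the face $a$" is the face containing $b_{a-1}$ and $b_a$. Every face is at bounded distance from one of these.

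### 1.2 Results

**Theorem 1.** As $N\to\infty$, in probability,
$$\frac{\max_{|a|\le N}\,(h(a)-h(0))}{\log N}\longrightarrow\frac{\sqrt2}{\pi}.$$
For $0<\alpha<1$, the number of $a\in\Lambda$ with $|a|\le N$ and $h(a)-h(0)\ge\alpha\frac{\sqrt2}{\pi}\log N$ is $N^{2-2\alpha^2+o(1)}$, in probability.

For points $a_1,\dots,a_n\in\Lambda$, put $r=\min_{i\ne j}|a_i-a_j|$. The next two theorems hold as $r\to\infty$, uniformly in the positions. The distances need not be comparable.

**Theorem 2.** For all real $\gamma_1,\dots,\gamma_n$ with sum zero,
$$\mathbb E\,e^{\sum_j\gamma_jh(a_j)}=\prod_jC(\gamma_j)\prod_{i<j}|a_i-a_j|^{-\gamma_i\gamma_j/2\pi^2}\,\big(1+O(r^{-1/4})\big).$$
Here $C(\gamma)=(2\sin\theta)^{\gamma^2/4\pi^2}\,|\mathsf G(1+i\gamma/2\pi)|^2$, and $\mathsf G$ is the Barnes function.

A *hole* is any finite set $O$ of vertices of the uniform honeycomb lattice. Its *charge* $q(O)$ is its number of black vertices minus its number of white vertices. One-vertex holes are *monomers*, written $\bullet$ and $\circ$. A hole is *admissible* if its complement has a perfect matching. Let $\mathbb T_N$ be the lattice modulo $N\Lambda$, and let $\mathrm M(\cdot)$ count perfect matchings.

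**Theorem 3.** If $q(O)=0$, the limit
$$\omega(O)=\lim_{N\to\infty}\mathrm M(\mathbb T_N\setminus O)/\mathrm M(\mathbb T_N)$$
exists. The function $\omega$ has a unique translation-invariant extension to all holes such that $\omega(\bullet)=\omega(\circ)>0$ and, for all holes $O_1,\dots,O_n$,
$$\omega\Big(\bigcup_j(O_j+a_j)\Big)=\prod_j\omega(O_j)\prod_{i<j}|a_i-a_j|^{q(O_i)q(O_j)/2}\,\big(1+O(r^{-1/4})\big).$$
Moreover, $\omega(O)>0$ exactly when $O$ is admissible.

### 1.3 Previous results

**The maximum.** The height function converges to the Gaussian free field [Ke2], but this does not determine its maximum. The leading order of the maximum is known for the discrete Gaussian free field [BDG] and for Ginzburg–Landau fields (Belius and Wu [BW]). Belius and Wu pose the corresponding problem for dimers, and I know of no earlier solution. Theorem 1 solves it for the infinite-volume measures. Domains with boundary and lower-order terms are not treated here.

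**Exponential moments.** For two points on a lattice line, the leading asymptotics in Theorem 2 are a case of the Fisher–Hartwig theorem [Ba]. Dubédat [D], following work of Pinson, obtained multipoint asymptotics for *imaginary* exponents on Temperleyan isoradial graphs. The maximum requires large *real* exponents and points separated on many different scales. Bourgade and Falconet [BF] proved related asymptotics for unitary Brownian motion.

**Holes.** Theorem 3 was conjectured by Ciucu in 2008 [C3, Conjecture 1]. He had proved it for triangles of even side and for certain unions of triangles of side two [C1]. Other special configurations, defined through large hexagons, are treated in [C2, CF, G]. On the square lattice, Dubédat [D] proved the analogue for monomers, and Ciucu [C4] proved one for clusters along a diagonal. The introduction of [C5] surveys these results and their extensions to other periodic graphs. Theorem 3 has no restriction on shape, parity or position.

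### 1.4 Method

In [C1], a charged hole is given a meaning by adding neutralising holes and sending them to infinity. Correlations become determinants of fixed size, whose entries are asymptotically a Cauchy kernel plus its conjugate.

In our problems the determinants grow with the distances. We use Ciucu's neutralisation to construct the inverse Kasteleyn matrix of a single charged defect. Moving one defect by one step then changes the correlation by a determinant of fixed size. Neutralisation is used again to factorise the constants.

The plan of moving a singularity step by step is taken from [D]. The compactness argument of Lemma 6 is modelled on gluing arguments in elliptic analysis, as in [PR]. Section 7 uses Kistler's multiscale second moment method [Ki].

## 2. Defects and determinants

In formulas, $b_z$ and $w_z$ both stand for the number $z$. Functions on black vertices are columns, and functions on white vertices are rows. Put
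$$\langle z\rangle=1+|z|,\qquad \chi(x+\tau y)=\zeta_0^x\xi_0^y,\qquad \kappa=\frac{i}{2\pi\xi_0P_\xi(\zeta_0,\xi_0)},\qquad \varepsilon=\frac1{40}.$$
Fix a smooth function $\eta$ equal to $1$ on $|z|\le1$ and to $0$ on $|z|\ge2$. Write $\eta_\ell(z)=\eta(z/\ell)$.

We use the standard asymptotics [KOS, Section 4]
$$K^{-1}(b,w)=2\operatorname{Re}\frac{\kappa\,\chi(b-w)}{b-w}+O(|b-w|^{-2}).\tag{2}$$
For smooth $\phi$, Taylor's formula and the definition of $\tau$ give
$$K(\chi\phi)=\frac{\operatorname{Im}\tau}{\pi\kappa}\,\chi\,\bar\partial\phi+O(|\nabla^2\phi|),\qquad (\bar\chi\phi)K=-\frac{\operatorname{Im}\tau}{\pi\kappa}\,\bar\chi\,\bar\partial\phi+O(|\nabla^2\phi|).\tag{3}$$
The error terms are suprema over a bounded neighbourhood.

### 2.1 Defects

A *connection* $U$ assigns a nonzero real number to each edge. Given also a finite vertex set $O$, take the matrix $K(w,b)U(wb)$ and attach to each vertex of $O$ an extra pendant vertex, with entry $1$. Pendant edges are forced in a matching, so this deletes $O$. An extra vertex has the position of its neighbour.

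A *gauge change* multiplies rows and columns by nonzero reals. Up to gauge, $U$ is determined by its *monodromies*, the alternating products around faces.

The *cut of strength $\lambda$ at $a$* is the connection equal to $\lambda$ on the edges $b_zw_z$ and $b_zw_{z-1}$ for $z=a-1,a-2,\dots$, and to $1$ elsewhere. Its only nontrivial monodromy is $\lambda$, at the face $a$.

We use two kinds of *defect* at the origin. Each has an *exponent* $s$.

- **A twist $\gamma\in\mathbb R$.** Here $O=\emptyset$, $U$ is the cut of strength $e^\gamma$, and $s=\gamma/2\pi i$.
- **A hole $O$.** For each $v\in O$, choose an adjacent face and multiply its monodromy by $-1$. Take $U=\pm1$ with these monodromies, equal outside a finite set to the cut of strength $(-1)^{q(O)}$. Put $s=q(O)/2$. Up to gauge, the choice of faces affects only edges at deleted vertices.

A *system* $S$ is a list of defects, all twists or all holes, translated to points $a_1,\dots,a_n$. We multiply their connections and call the resulting matrix $K_S$. The system is *neutral* if $\sum s_j=0$. For $n=1$ we put $r=\infty$. Constants may depend on the weights and the list, but never on the positions. Define
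$$\Phi(z)=\prod_j(z-a_j)^{s_j},\qquad \Psi(z)=\prod_j\langle z-a_j\rangle^{\operatorname{Re}s_j},\qquad d(z)=\min_j\langle z-a_j\rangle.$$
We use principal branches. On a cut, black vertices take the value from below and white vertices the value from above. At the $a_j$ and at extra vertices, we set $\Phi^{\pm1}=0$. At all other vertices $|\Phi|\asymp\Psi$.

Cuts that pass right through a disc can be removed from it by a gauge change with factors bounded above and below in absolute value. The same change replaces $\Phi$ by its analytic continuation across those cuts. We call this *clearing* the disc. Our estimates are unaffected by it.

### 2.2 Determinants

Suppose that $S$ and $S'$ have the same total exponent. After a gauge change, $V=K_{S'}-K_S$ has finitely many nonzero entries. Here we add isolated edges of weight $1$ where necessary, so that the extra vertices can be identified.

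In particular, a neutral system has a gauge in which $U=1$ outside a finite set. In that gauge define the finite determinant
$$Z(S)=\big|\det\big(I+(K_S-K)K^{-1}\big)\big|\prod_e|U(e)|^{-p_e}.$$
For twists, (1) shows that the determinant is $\mathbb E\prod_{e\in M}U(e)$. The product $\prod_eU(e)^{1_{e\in M}-p_e}$ is gauge invariant. Taking $U$ supported on dual paths from a common face to the $a_j$, we get
$$Z(S)=\mathbb E\,e^{\sum_j\gamma_jh(a_j)}.\tag{4}$$

If $Z(S)=0$, then $K_Sf=0$ has a nonzero solution $f=K^{-1}\varphi=O(\langle z\rangle^{-1})$, with $\varphi$ finitely supported. Otherwise
$$G_S=K^{-1}\big(I+(K_S-K)K^{-1}\big)^{-1}$$
is a right inverse of $K_S$, each column of which is $O(\langle z\rangle^{-1})$. Multiplicativity of determinants then gives
$$\frac{Z(S')}{Z(S)}=|\det(I+VG_S)|\prod_e|U'(e)/U(e)|^{-p_e}.\tag{5}$$
This formula is invariant under a simultaneous gauge change of $S$ and $S'$.

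**Lemma 4.** For every neutral hole $O$, the limit $\omega(O)$ exists and equals $Z(O)$.

*Proof.* For $\nu\in\{\pm1\}^2$, let $K^\nu$ and $K_O^\nu$ be the matrices on $\mathbb T_N$ with the signs $\nu$ on the two seams.

Consider two matchings of $\mathbb T_N\setminus O$ whose numbers of seam crossings agree modulo $2$. They differ by contractible cycles, each bounding a disc, and by an even number of parallel noncontractible cycles, which bound annuli in pairs. Each such disc or annulus has an even number of interior vertices outside $O$.

By Euler's formula, the boundary of such a region contributes $(-1)^{\#\text{interior vertices}}$ to the relative sign of the two permutations. The connection contributes $(-1)^{\#\text{interior vertices in }O}$. So the two matchings have the same sign in the determinant.

Hence $\mathrm M(\mathbb T_N\setminus O)$ is the $\ell^1$ norm of the Fourier coefficients of $\nu\mapsto\det K_O^\nu$. The same holds for $O=\emptyset$. With $V=K_O-K$, it therefore suffices to prove
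$$\det K_O^\nu=\det(I+VK^{-1})\det K^\nu+o(\mathrm M(\mathbb T_N)).\tag{6}$$

The eigenvalues of $K^\nu$ are $P(\zeta,\xi)$ with $(\zeta^N,\xi^N)=\nu$. Unless $\nu=(1,1)$ and $3\mid N$, these points are at distance at least $c/N$ from the zeros of $P$. The entries of $(K^\nu)^{-1}$ are then Riemann sums converging to those of $K^{-1}$, and (6) follows.

In the remaining case $\det K^\nu=0$. Put a phase $e^{it}$ on one seam. Let $\Pi(t)$ be the product of $|P(e^{it/N}\zeta,\xi)|$ over the $N^2-2$ modes that do not vanish at $t=0$. It is even in $t$, and for $|t|\le1$,
$$|(\log\Pi)''|\le CN^{-2}\sum|P|^{-2}\le C\log N.$$
For a small fixed $t_0>0$, it follows that $\Pi(0)\le N\Pi(t_0)\le CN^3\mathrm M(\mathbb T_N)$. The last step holds because the two omitted eigenvalues have order $1/N$, and the full determinant has modulus at most $\mathrm M(\mathbb T_N)$.

The inverse of the matrix with phase $e^{it}$ is a matrix with bounded entries plus two rank-one terms. Each of these has entries of modulus $N^{-2}$ divided by an omitted eigenvalue. A determinant is affine in each rank-one term. Letting $t\to0$ gives $|\det K_O^\nu|\le CN^{-4}\Pi(0)=o(\mathrm M(\mathbb T_N))$. ∎

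## 3. Regular defects

Call a defect $D$ *regular* if, for every $\delta>0$, the only solution of $K_Df=0$ with $f=O(\langle z\rangle^{\operatorname{Re}s-\delta})$ is $f=0$.

**Lemma 5.** All twists and both monomers are regular.

*Proof.* Let $f$ be such a solution, with $\delta<1/2$. Put $\sigma=\operatorname{Re}s$ and $\lambda=e^{2\pi is}$. Take the monomers to be $b_0$ and $w_{-\tau}$. Both lie on the face $0$, so in all cases we may take $U$ to be the cut of strength $\lambda$.

Consider the distributions $\hat f_y=\sum_xf(x+\tau y)\zeta^{-x}$ on the unit circle. Away from the defect,
$$(k_1+k_2\zeta)\hat f_y+(k_3-k_4\zeta)\hat f_{y+1}=0.\tag{7}$$
On the open arc $I_+=\{|\arg\zeta|<\theta\}$ we have $|k_1+k_2\zeta|>|k_3-k_4\zeta|$. The reverse inequality holds on the opposite open arc $I_-$.

A polynomially bounded solution of (7) in an upper half-plane has all its $\hat f_y$ zero on $I_+$. Indeed, iterating (7) multiplies a test function supported in $I_+$ by a factor that decays exponentially with all its derivatives. In a lower half-plane the same holds with $I_-$.

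Put $u_x=f(x)$ for $x\in\mathbb Z$, with one exception: for the white monomer, let $u_0$ be the value that would satisfy the original equation at $w_{-\tau}$. Put $t=f(0)-u_0$, so that $t=0$ in the other cases. Then $u$ is row zero of a solution in the lower half-plane. Also $\lambda u1_{x<0}+u1_{x\ge0}+t1_{x=0}$ is row zero of a solution in the upper half-plane. Define
$$g(\zeta)=\frac t2+\sum_{x\ge0}u_x\zeta^{-x}\quad(|\zeta|>1),\qquad g(\zeta)=\frac t2-\sum_{x<0}u_x\zeta^{-x}\quad(|\zeta|<1).$$
Its distributional boundary values satisfy $g_{\rm out}=g_{\rm in}$ on $I_-$ and $g_{\rm out}=\lambda g_{\rm in}$ on $I_+$.

For a twist, let $m=\big((\zeta-\zeta_0)/(\zeta-\bar\zeta_0)\big)^{\pm s}$, with the sign that cancels this jump. For a monomer, let $m=\big((\zeta-\zeta_0)(\zeta-\bar\zeta_0)\big)^s$. In both cases the branch cut is $I_+$. Then $gm$ extends holomorphically to $\mathbb C\setminus\{\zeta_0,\bar\zeta_0\}$.

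Near $\zeta_0$, the bound on $u$ gives
$$|gm|\le C|\zeta-\zeta_0|^{\sigma}\,\big||\zeta|-1\big|^{\delta-1-\sigma}.$$
Apply the mean value inequality to the subharmonic function $|gm|^{1/2}$ on the disc of radius $|\zeta-\zeta_0|/2$ about $\zeta$. This gives $|gm|\le C|\zeta-\zeta_0|^{\delta-1}$. So $\zeta_0$ is removable, and likewise $\bar\zeta_0$.

The function $gm$ is bounded at infinity; for the black monomer this uses $u_0=0$. It is therefore constant. The constant is zero, because $m(\infty)=0$ for the white monomer and $g(0)=0$ otherwise. Thus $t=0$ and $u=0$.

Finally, $k_3-k_4\zeta$ has no zero on the circle outside $I_+$, and $k_1+k_2\zeta$ has none outside $I_-$. So (7) gives $f=0$ row by row. The value at an extra vertex then vanishes too. ∎

## 4. The inverse of $K_S$

In Sections 4–6, all defects are assumed regular.

**Lemma 6.** Fix $\delta_0,\dots,\delta_n>0$ with sum less than $1$. For an arbitrary extra point $a_0\in\Lambda$, put
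$$\rho(z)=\Psi(z)\prod_{j=0}^n\langle z-a_j\rangle^{-\delta_j},\qquad d_0(z)=\min_{0\le j\le n}\langle z-a_j\rangle.$$
There are constants $C$ and $r_0$, independent of $a_0$, such that for $r\ge r_0$ and all $f=O(\rho)$,
$$\sup|f|/\rho\le C\sup d_0|K_Sf|/\rho.$$

*Proof.* Suppose not. Then there is a sequence of configurations with $r\to\infty$, and of real functions $f$, such that $\sup|f|/\rho=1$ and $\sup d_0|K_Sf|/\rho\to0$. Translate so that $|f|\ge\rho/2$ at a vertex with position $0$. Divide $f$ by $\rho(0)$ and put $\ell=d_0(0)$. We pass to subsequences freely.

*Case 1: $\ell$ is bounded.* The set $J$ of indices $0\le j\le n$ with $a_j$ bounded is nonempty, and it contains at most one $j\ge1$. Clear the other cuts from growing discs. Then $f$ converges pointwise to a nonzero solution for a single defect, possibly the zero twist. The limit is $O(\langle z\rangle^{\operatorname{Re}s-\sum_J\delta_j})$, contradicting regularity.

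*Case 2: $\ell\to\infty$.* Let $J$ be the nonempty set of $j$ for which $a_j/\ell$ has a finite limit $\alpha_j$. Then $|\alpha_j|\ge1$. Let $B$ be a closed disc avoiding the $\alpha_j$, and clear $\ell B$. There $f=O(1)$ and $Kf=o(1/\ell)$.

Let $\phi$ be a cutoff at scale $\ell$, supported in $\ell B$ and equal to $1$ on a smaller concentric disc. Then
$$\phi f=K^{-1}[K,\phi]f+K^{-1}\phi Kf.$$
The second term is $o(1)$ by (2). The function $[K,\phi]f$ is $O(1/\ell)$ and is supported on $O(\ell^2)$ vertices. So, well inside $\{\phi=1\}$, (2) gives
$$f(b)=\operatorname{Re}\big[\chi(b)F(b/\ell)\big]+o(1),$$
where the functions $F$ are holomorphic and uniformly bounded.

On $\ell B$, the holomorphic function $\Phi/\Psi(0)$ is bounded above and below. By Montel's theorem,
$$f(b)=\operatorname{Re}\Big[\chi(b)\frac{\Phi(b)}{\Psi(0)}\,\varphi(b/\ell)\Big]+o(1)\tag{8}$$
for a fixed holomorphic function $\varphi$.

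Since $\chi(b+1)/\chi(b)=\zeta_0$ is not real, (8) at $b$ and $b+1$ determines and bounds $\varphi$. Moreover, (8) is unchanged by clearing. The local functions therefore patch to a single-valued holomorphic function on $\mathbb C\setminus\{\alpha_j\}$, with
$$|\varphi(z)|\le C\prod_{j\in J}|1-z/\alpha_j|^{-\delta_j}.$$
As $\sum\delta_j<1$, all singularities are removable, even if some $\alpha_j$ coincide. As $J\neq\emptyset$, $\varphi$ vanishes at infinity. So $\varphi=0$, contradicting $|f(0)|\ge1/2$. ∎

We shall often use the elementary bound
$$\sum_{z\in\Lambda}\langle b-z\rangle^{\varepsilon-1}\langle z-a\rangle^{-2}\le C\langle b-a\rangle^{2\varepsilon-1}.\tag{9}$$

**Proposition 7.** For $r$ large, every system, neutral or not, has a real kernel $G_S$ with $K_SG_S=I$, $G_SK_S=I$ and
$$|G_S(b,w)|\le C\,\frac{\Psi(b)}{\Psi(w)}\,\langle b-w\rangle^{\varepsilon-1}.\tag{10}$$
It has the following properties.

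(a) If $f=O(\Psi\langle z\rangle^{-1/2})$ and $K_Sf=O(\Psi\langle z\rangle^{-2})$, then $f=G_S(K_Sf)$.

(b) If $d(w)$ is large and $|b-w|\ge d(w)/4$, then
$$G_S(b,w)=2\operatorname{Re}\frac{\kappa\,\chi(b-w)\,\Phi(b)}{(b-w)\,\Phi(w)}+O\Big(\frac{\Psi(b)}{\Psi(w)}\,\frac{d(b)^{2\varepsilon-1}}{d(w)}\Big).$$

(c) If $d(w)$ is large and $b$ is adjacent to $w$, then $G_S(b,w)=K^{-1}(b,w)+O(1/d(w))$ after clearing.

*Proof.* Let $S$ be neutral. The gauge change used in Section 2.2 is bounded for each fixed $S$. Lemma 6 therefore shows that $Z(S)\ne0$, so $G_S$ exists.

Apply Lemma 6 to $G_S(\cdot,w)$ with $a_0=w$, $\delta_0=1-\varepsilon/2$ and $\delta_j=\varepsilon/(3n)$ for $j\ge1$. This gives $|G_S(b,w)|\le C\rho(b)/\rho(w)$. Since $\langle w-a_j\rangle\le\langle b-a_j\rangle\langle b-w\rangle$, we obtain (10).

If $S$ is not neutral, neutralise it with one twist or with monomers; these are regular by Lemma 5. Send the added defects to infinity and away from each other, clearing their cuts. The bound (10) is uniform, and their contribution to $\Psi(b)/\Psi(w)$ tends to $1$. A subsequence of the kernels therefore converges to a right inverse $G_S$ satisfying (10). By Lemma 6 this inverse is unique, so the whole sequence converges.

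For (a), note that $f-G_S(K_Sf)$ is annihilated by $K_S$ and is $O(\Psi\langle z\rangle^{-1/2})$, by (9). It vanishes by Lemma 6 with $\sum\delta_j=1/2$. Taking $f$ finitely supported gives $G_SK_S=I$.

For (b) and (c), clear the disc of radius $d(w)/2$ about $w$. Let $\Gamma(b)$ be the main term in (b), and let $\Gamma_0(b)$ be the main term in (2). Put
$$f(b)=\Gamma(b)+\eta_{d(w)/8}(b-w)\,\big(K^{-1}(b,w)-\Gamma_0(b)\big).$$
Near $w$ this means $K^{-1}+(\Gamma-\Gamma_0)$, where the poles in the bracket cancel. We claim that
$$|K_Sf-1_{\{w\}}|(z)\le C\,\frac{\Psi(z)}{\Psi(w)}\,\frac1{d(w)\,d(z)^2}.\tag{11}$$

- In the cleared disc, $\Gamma-\Gamma_0=2\operatorname{Re}(\chi\phi)$ with $\phi$ holomorphic and $\phi''=O(d(w)^{-3})$. So (3) proves (11) where the cutoff equals $1$.
- Where the cutoff varies, the second term of $f$ contributes $O(d(w)^{-3})$, by (2) and (3).
- For $|z-w|\ge d(w)/9$ we have $d(z)\le10|z-w|$. So (3) bounds $K_S\Gamma$ as claimed, except at bounded distance from a defect. There the size of $\Gamma$ itself gives the bound.

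By (a), (9), (10) and (11), the difference $G_S(b,w)-f(b)$ is bounded by the error term in (b), for every $b$. This proves (b). It also proves (c), since $\Gamma-\Gamma_0=O(1/d(w))$ near $w$. ∎

## 5. Moving one defect

**Proposition 8.** Let $S$ be neutral, and obtain $S'$ by moving its first defect $D$ by a fixed vector $\Delta\in\Lambda$. Then
$$\frac{Z(S')}{Z(S)}=1+2\operatorname{Re}\Big(s_1\Delta\sum_{j\ge2}\frac{s_j}{a_1-a_j}\Big)+O(r^{-5/4}).$$

*Proof.* We may assume $n\ge2$ and $a_1=0$. Write $s=s_1$ and $\sigma=\operatorname{Re}s$. Clear the other cuts from the disc of radius $r/2$. There $K_S=K_D$, and $\Phi$ is a constant multiple of $z^s\Theta(z)$, where
$$\Theta(z)=\prod_{j\ge2}(1-z/a_j)^{s_j}.$$
Put $E=\Theta'(0)=-\sum_{j\ge2}s_j/a_j=O(1/r)$.

**Step 1: two solutions for $D$ alone.** Let $f_0=\chi z^s$ on black vertices and $g_0=\bar\chi z^{-s}$ on white vertices. By (3), $K_Df_0=O(\langle z\rangle^{\sigma-2})$ and $g_0K_D=O(\langle z\rangle^{-\sigma-2})$. Define
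$$F=f_0-G_D(K_Df_0),\qquad H=g_0-(g_0K_D)G_D.$$
Then $K_DF=0$ and $HK_D=0$. By (9) and (10),
$$F-f_0=O(\langle z\rangle^{\sigma-1+2\varepsilon}),\qquad H-g_0=O(\langle z\rangle^{-\sigma-1+2\varepsilon}).\tag{12}$$

**Step 2: the influence of the other defects.** Put $X=G_S-G_D$. We show that, for $b,w$ in a fixed finite set,
$$X(b,w)=2\operatorname{Re}\big[\kappa E\,F(b)H(w)\big]+O(r^{-5/4}).\tag{13}$$
Take $\ell=r^{2/3}$. In the cleared disc, $K_DX=0$ and $XK_D=0$. Hence
$$\eta_{4\ell}\,X\,\eta_\ell=G_D\,[K_D,\eta_{4\ell}]\;X\;[\eta_\ell,K_D]\,G_D.\tag{14}$$
The right side involves $X(b',w')$ only where $|b'|$, $|w'|$ and $|b'-w'|$ all have order $\ell$. There Proposition 7(b), applied to $S$ and to $D$, gives
$$\begin{aligned}X(b',w')&=2\operatorname{Re}\Big[\kappa f_0(b')g_0(w')\,\frac{\Theta(b')/\Theta(w')-1}{b'-w'}\Big]+O(\ell^{2\varepsilon-2})\\&=2\operatorname{Re}\big[\kappa Ef_0(b')g_0(w')\big]+O(\ell^{2\varepsilon-2}).\end{aligned}$$
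The second line uses $\ell/r^2=\ell^{-2}$.

By (10), row $b$ of $G_D[K_D,\eta_{4\ell}]$ has absolute sum $O(\ell^{\varepsilon-\sigma})$. Column $w$ of $[\eta_\ell,K_D]G_D$ has absolute sum $O(\ell^{\varepsilon+\sigma})$. So the error term contributes $O(\ell^{4\varepsilon-2})=O(r^{-5/4})$ to (14).

For the main term, at the fixed vertex $b$,
$$G_D[K_D,\eta_{4\ell}]f_0=f_0-G_D(\eta_{4\ell}K_Df_0)=F+O(\ell^{\varepsilon-1}).$$
Likewise $g_0[\eta_\ell,K_D]G_D=H+O(\ell^{\varepsilon-1})$ at $w$. Since $E=O(1/r)$, this proves (13).

**Step 3: the determinant.** Let $D'$ be the translate of $D$, in a gauge in which $V=K_{D'}-K_D$ is finitely supported. The matrix $I+VG_D$ is invertible: a null vector $\varphi$ would give a solution $G_D\varphi$ contradicting the regularity of $D'$. Define
$$F'=F-G_D(I+VG_D)^{-1}VF.$$
Then $VF'=(I+VG_D)^{-1}VF$ and $K_{D'}F'=0$. We have
$$\det(I+VG_S)=\det(I+VG_D)\,\det\big(I+(I+VG_D)^{-1}VX\big).$$
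These determinants have fixed size. Expanding the last one to first order, (5) and (13) give
$$Z(S')/Z(S)=A(D,\Delta)\,\Big(1+2\operatorname{Re}\big[\kappa E\cdot HVF'\big]+O(r^{-5/4})\Big),\tag{15}$$
where $A(D,\Delta)>0$ depends only on $D$ and $\Delta$.

**Step 4: $HVF'=s\Delta/\kappa$.** In this step, translated functions are continued across the cut. Both $F'$ and $\chi(\Delta)F(\cdot-\Delta)$ solve the equation for $D'$, and both equal $f_0+O(\langle z\rangle^{\sigma-1+2\varepsilon})$. By regularity they coincide. With $R=F-f_0$, we get
$$u:=F'-F=-s\Delta\,\chi z^{s-1}+\big[\chi(\Delta)R(z-\Delta)-R(z)\big]+O(\langle z\rangle^{\sigma-2}).\tag{16}$$

The vector $VF'=-K_Du$ is finitely supported, and $HK_D=0$. So for all large $\ell$,
$$HVF'=H[K_D,\eta_\ell]\,u.$$
The row $H[K_D,\eta_\ell]$ is supported where $|z|\asymp\ell$. By (3) and (12) it equals
$$\psi+O(\ell^{-\sigma-2+2\varepsilon}),\qquad \psi=\frac{\operatorname{Im}\tau}{\pi\kappa}\,g_0\,\bar\partial\eta_\ell.$$
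Since $u=O(\ell^{\sigma-1+2\varepsilon})$ there, the error contributes $o(1)$.

Products of $\psi$ with the terms of (16) are single-valued, so we may shift the summation variable. The bracket in (16) then contributes
$$\sum_z\big[\chi(\Delta)\psi(z+\Delta)-\psi(z)\big]R(z)=O\big(\ell^2\cdot\ell^{-\sigma-2}\cdot\ell^{\sigma-1+2\varepsilon}\big)=o(1).$$
The last term of (16) also contributes $o(1)$. The first term gives a Riemann sum with cell area $\operatorname{Im}\tau$, which converges to
$$-\frac{s\Delta}{\pi\kappa}\int_{\mathbb C}\frac{\bar\partial\eta}{z}\,d^2z=\frac{s\Delta}{\kappa}.$$

**Step 5: $A=1$.** By (15), $A(D,\Delta)$ is the limit of $Z(S')/Z(S)$ for any neutral list containing $D$. So it is multiplicative in $\Delta$.

For a twist, use the list $(\gamma,-\gamma)$. Jensen's inequality gives $Z\ge1$. If $A(D,\Delta)<1$, repeated moves by $\Delta$ would force $Z\to0$. Thus $A(D,\pm\Delta)\ge1$, and so $A=1$.

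For a monomer, $Z=\omega$ is invariant under rotation by $120^\circ$ about it. So $A$ takes the same value at the three rotations of $\Delta$. These sum to zero, so $A^3=1$.

For any other regular hole, neutralise it by monomers and move all the defects by $\Delta$, one at a time. This leaves $Z$ unchanged, so again $A=1$. ∎

## 6. Coulomb's law for regular defects

**Proposition 9.** Every neutral list $\mathcal A$ of regular defects has a constant $\mathcal C(\mathcal A)>0$ such that
$$Z(S)=\mathcal C(\mathcal A)\prod_{i<j}|a_i-a_j|^{2s_is_j}\,\big(1+O(r^{-1/4})\big).$$
For two neutral lists of the same kind, $\mathcal C(\mathcal A\cup\mathcal B)=\mathcal C(\mathcal A)\,\mathcal C(\mathcal B)$.

*Proof.* The numbers $s_is_j$ are real. Put
$$\Xi(a)=\log Z(S)-\sum_{i<j}2s_is_j\log|a_i-a_j|.$$
By Proposition 8, a bounded move of the points changes $\Xi$ by $O(r^{-5/4})$.

Let $a$ and $a'$ be configurations with large separations $r$ and $r'$. Fix in advance $n^2$ pairwise nonparallel lattice vectors. There are fewer than $n^2$ differences $a_i-a_j$ and $a'_i-a'_j$ with $i<j$. So one of our vectors, say $v$, spans a line making an angle at least $c>0$ with all of them.

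Move $a_j$ to $a_j+tjv$ for $t=0,1,2,\dots$. The separation at time $t$ is at least $c'(r+t)$. The total change of $\Xi$ is therefore
$$O\Big(\sum_{t\ge0}(r+t)^{-5/4}\Big)=O(r^{-1/4}).$$
Do the same for $a'$. At time $t$ the two configurations differ by a number of steps independent of $t$, so their values of $\Xi$ differ by $o(1)$ as $t\to\infty$. Hence
$$|\Xi(a)-\Xi(a')|\le C(r^{-1/4}+r'^{-1/4}),$$
which proves the first claim.

For the second, fix well-separated positions for $\mathcal A$ and for $\mathcal B$, and translate $\mathcal B$ to infinity. Since $K^{-1}$ tends to zero, the determinant defining $Z$ factorises in the limit. By neutrality, the product of the cross factors $|a_i-a_j|^{2s_is_j}$ tends to $1$. Now let the separations within $\mathcal A$ and $\mathcal B$ grow, and use the uniformity of the first claim. ∎

**Proof of Theorem 2.** For twists, $2s_is_j=-\gamma_i\gamma_j/2\pi^2$. By (4), Lemma 5 and Proposition 9, only the constant remains to be found.

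For $x\in\mathbb Z$, let $n_x$ be the indicator that $b_x$ is matched to $w_x$ or $w_{x-1}$. By (1) and a residue computation in $\xi$, the process $(n_x)$ is determinantal with kernel $\frac1{2\pi}\int_{-\theta}^{\theta}e^{i(x-x')t}dt$. Also $h(x+1)-h(x)=n_x-\theta/\pi$.

Thus $\mathbb E\exp(\gamma\sum_{0\le x<m}n_x)$ is the $m\times m$ Toeplitz determinant whose symbol is $e^\gamma$ on $I_+$ and $1$ on $I_-$. By the Fisher–Hartwig theorem [Ba], it is asymptotic to
$$e^{\gamma m\theta/\pi}\,(2m\sin\theta)^{\gamma^2/2\pi^2}\,|\mathsf G(1+i\gamma/2\pi)|^4.$$
Hence $\mathcal C(\gamma,-\gamma)=C(\gamma)^2$.

The law of $(n_x)$ is invariant under $x\mapsto-1-x$. So the processes $h(x)-h(0)$ and $h(0)-h(-x)$ on $\mathbb Z$ have the same law. Taking all $a_j\in\mathbb Z$ shows that $\mathcal C(\gamma_1,\dots,\gamma_n)=\mathcal C(-\gamma_1,\dots,-\gamma_n)$. Splitting the list of all $2n$ twists in two ways gives
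$$\mathcal C(\gamma_1,\dots,\gamma_n)^2=\prod_j\mathcal C(\gamma_j,-\gamma_j)=\prod_jC(\gamma_j)^2.\qquad∎$$

## 7. Proof of Theorem 1

Put $X=\sqrt2\,\pi h$ and $L=\log N$. For linear forms $Y=\sum t_jX(a_j)$ and $Y'=\sum t'_jX(a'_j)$ whose coefficients sum to zero, define
$$Q(Y,Y')=-\sum_{i,j}t_it'_j\log\langle a_i-a'_j\rangle.$$
For fixed coefficients and arbitrary positions, Theorem 2 gives
$$\log\mathbb E\,e^{Y}=\tfrac12Q(Y,Y)+O(1).\tag{17}$$
Indeed, bounded moves make the points well separated. They change both sides by $O(1)$, because $h$ is Lipschitz.

### Averages

Fix a large integer $m$. For integers $\varrho\ge0$, put
$$X_\varrho(a)=\frac1m\sum_{i=1}^mX(a+i\varrho),$$
so that $X_0(a)=X(a)$. If $|a|,|a'|,\varrho,\varrho'\le N$ and $N\ge N_0(m)$, then
$$\frac1{m^2}\sum_{i,j=1}^m\log\langle a+i\varrho-a'-j\varrho'\rangle=\log\big\langle\max(\varrho,\varrho',|a-a'|)\big\rangle+O(L/m),\tag{18}$$
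with an absolute implied constant. To see this, suppose $\varrho\ge\varrho'$. For each $j$, at most one $i$ gives a distance below $\varrho/2$. All other distances are comparable to the maximum, with constants depending only on $m$.

In particular, the form $X_\varrho(a)-X_N(0)$ has $Q$-variance $L-\log\langle\varrho\rangle+O(L/m)$.

### Upper bounds

For fixed $v>0$, (17) and Markov's inequality give, uniformly in $|a|\le N$,
$$\mathbb P\big(|X(a)-X_N(0)|\ge vL\big)\le N^{-v^2/2+O(v^2/m)}.$$
For $m$ large, this shows that $(X(0)-X_N(0))/L\to0$ in probability. Summing over $a$ and taking $m$ arbitrarily large gives both upper bounds in the theorem.

### Lower bounds

Fix $0<u<2$, a small $\beta>0$ and an integer $J\ge8/\beta$. Then take $m$ large. Put
$$R=N^{1-\beta},\qquad \ell=\log R,\qquad \varrho_0=0,\qquad \varrho_k=\lceil R^{k/J}\rceil\quad(1\le k\le J).$$
The form $X_{\varrho_J}(a)-X_N(0)$ has $Q$-variance $\beta L+O(L/m)$. By (17) and a union bound, with probability tending to one,
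$$\max_{|a|\le N}|X_{\varrho_J}(a)-X_N(0)|\le3\sqrt\beta\,L.\tag{19}$$

Let $Y_k(a)=X_{\varrho_k}(a)-X_{\varrho_J}(a)$ and $v_k=1-k/J$. By (18),
$$Q\big(Y_k(a),Y_j(a')\big)=\ell\min(v_k,v_j,v)+O(L/m),\qquad v=\Big(1-\frac{\log\langle a-a'\rangle}{\ell}\Big)_+.\tag{20}$$
Define
$$W(a)=\frac{e^{uY_0(a)}}{\mathbb E\,e^{uY_0(a)}},\qquad \mathcal G(a)=\big\{|Y_k(a)-uv_k\ell|\le\ell/J\text{ for all }k\big\},$$
and let $\Sigma=\sum_{|a|\le N}W(a)1_{\mathcal G(a)}$.

*First moment.* By (17) and (20), for $t=\pm1/J$,
$$\mathbb E\big[W(a)\,e^{t(Y_k(a)-uv_k\ell)}\big]\le e^{\ell/(2J^2)+O(L/m)}.$$
Markov's inequality then gives $\mathbb E[W(a)1_{\mathcal G(a)^c}]\to0$. Thus $\mathbb E\Sigma\sim\#\{a\in\Lambda:|a|\le N\}$.

*Distant pairs.* Suppose $|a-a'|\ge N^{1-\beta/2}$. The forms $Y_0(a)$ and $Y_0(a')$ involve two neutral clusters of diameter $o(|a-a'|)$. All distances among their $2m+2$ points tend to infinity. So Theorem 2 gives $\mathbb E[W(a)W(a')]=1+o(1)$, uniformly.

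*Close pairs.* For the other pairs, choose $k$ with $v-1/J\le v_k\le v$. On $\mathcal G(a)$ we have $Y_k(a)\le(uv_k+1/J)\ell$. By (17) and (20),
$$\begin{aligned}\mathbb E\big[W(a)W(a')1_{\mathcal G(a)}\big]&\le e^{(u^2v_k+u/J)\ell}\;\mathbb E\big[W(a)W(a')e^{-uY_k(a)}\big]\\&=\exp\big((u^2v-u^2v_k/2+u/J)\,\ell+O(L/m)\big)\\&\le\max\big(1,R/\langle a-a'\rangle\big)^2\,N^{4/J+O(1/m)}.\end{aligned}$$
The sum over all close pairs is at most $N^{4-\beta+4/J+O(1/m)}=o(N^4)$.

Hence $\Sigma/\mathbb E\Sigma\to1$ in probability. On $\mathcal G(a)$ we have $W(a)\le N^{u^2/2+\beta}$. So, with probability tending to one, $\mathcal G(a)$ holds for at least $cN^{2-u^2/2-\beta}$ points $a$. By (19), these points satisfy
$$X(a)-X(0)\ge\big(u-O(\sqrt\beta)\big)L.$$
Taking $u$ slightly above $2\alpha$ and $\beta$ small gives the lower bound on the number of high points. Taking $u$ close to $2$ gives the lower bound on the maximum. ∎

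## 8. Proof of Theorem 3

**Lemma 10.** Every admissible hole is regular.

*Proof.* Let $O$ be admissible with charge $q$, and fix $0<\delta<1/2$. Let $T$ be a system of $|q|$ monomers of total charge $q$; if $q=0$, it is the empty hole. Place the monomers so far apart that Proposition 7 applies, and also Lemma 6 with $\sum\delta_j=\delta$. Put $V=K_O-K_T$.

Suppose $K_Of=0$ and $f=O(\langle z\rangle^{q/2-\delta})$. Lemma 6 gives $f=-G_TVf$, and hence $(I+VG_T)Vf=0$. It therefore suffices to show that $\det(I+VG_T)\ne0$.

Let $Y$ be a set of neutralising monomers going to infinity, as in Proposition 7. By (5) and Lemma 4,
$$|\det(I+VG_T)|=\lim_Y\lim_{N\to\infty}\frac{\mathrm M(\mathbb T_N\setminus(O\cup Y))}{\mathrm M(\mathbb T_N\setminus(T\cup Y))}.\tag{21}$$
We bound this ratio from below by a local modification of matchings.

*Matchings around $T$ are nearly flat.* Let $\mu$ be a subsequential local limit of the uniform measures on the matchings counted in the denominator, with the limits taken in the same order.

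Deleting both ends of an edge requires no change of connection, since we may choose the same face for both. So (5) gives, for disjoint edges $e=wb$ and $e'=w'b'$ away from $T$,
$$\mu(e)=|G_T(b,w)|,\qquad \mu(e,e')=|G_T(b,w)G_T(b',w')-G_T(b,w')G_T(b',w)|.$$
By Proposition 7(c), $\mu(e)\to1/3$ as $e\to\infty$. By (10), the covariance of the two edge indicators is $O(\langle b-b'\rangle^{2\varepsilon-2})$. Thus the signed sum of $1_{e\in M'}-1/3$ along any simple dual path of length $O(L)$ avoiding $T$ is $o(L)$ in probability, when $M'$ has law $\mu$.

*A frozen reference matching.* Take a lattice triangle of side $|q|$ and charge $q$, or a point if $q=0$. Extend its sides cyclically to three rays. They divide its complement into three sectors of angle $120^\circ$. Tile each sector by the lozenge spanned by its two boundary directions, and call the resulting matching $M_0$.

Let $B$ be a large disc containing the triangle, $O$ and $T$. For a perfect matching $M$ of the complement of $O$ or of $T$, define $u_M$ on the faces outside $B$ by the increments $1_{e\in M}-1_{e\in M_0}$, with value zero at a fixed face. It is integer-valued. It is single-valued because the charges agree.

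Conversely, an integer function with increments in $\{0,1\}-1_{e\in M_0}$ defines a matching outside $B$. This class of functions is closed under maxima, minima and the addition of integers.

Along lozenge sides of $M_0$ in the three ray directions, the signed increments of $1/3-1_{e\in M_0}$ all equal $1/3$ or all equal $-1/3$. Suppose the latter; in the other case, exchange maxima with minima below and reverse the signs. Each sector is spanned by two of these directions. The flatness estimate and the Lipschitz property, applied on a finite net, then show that
$$\mu\big(u_{M'}\le-cL\text{ on }L\le|z|\le2L\big)\to1\qquad(L\to\infty)\tag{22}$$
for some $c>0$.

*The modification.* Fix a perfect matching $M$ of the complement of $O$, and a large integer $k$ depending only on $B$. Consider
$$u=\min\big(\max(u_M,-k),\;u_{M'}+k\big).$$
Near $\partial B$ it equals $u_M$. If $cL\ge2k$ and the event in (22) holds, it equals $u_{M'}+k$ on $L\le|z|\le2L$.

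Use $M$ in $B$, the matching defined by $u$ out to radius $2L$, and $M'$ beyond. This turns $M'$ into a matching with the hole $O$ in place of $T$.

Fix $L$ so that the event in (22) has probability above $1/2$. Both the event and the modification involve only a fixed finite set of edges. So the modification applies on the tori as well, and is boundedly many-to-one. The limit (21) is therefore positive. ∎

**Completion of the proof.** Lemma 4 gives the existence of $\omega$ for neutral holes. By Lemma 10, Proposition 9 applies to every neutral list of admissible holes, with $2s_is_j=q(O_i)q(O_j)/2$.

Put $c=\mathcal C(\bullet,\circ)^{1/2}$. For admissible $O$, let $\mathcal N(O)$ be the list of $|q(O)|$ monomers that neutralises it, and define
$$\omega(O)=c^{-|q(O)|}\,\mathcal C\big(O,\mathcal N(O)\big)>0.$$
For inadmissible $O$, put $\omega(O)=0$. Then $\omega(\bullet)=\omega(\circ)=c$.

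This agrees with the torus limit when $q(O)=0$. In the inadmissible case, $\mathbb T_N\setminus O$ has no perfect matching for large $N$, by compactness. Compactness also shows that if some $O_j$ is inadmissible, so is $\bigcup_j(O_j+a_j)$ for large $r$. Both sides of the asserted formula then vanish. So assume that all $O_j$ are admissible.

Suppose first that the list is neutral, and put $p=\frac12\sum_j|q(O_j)|$. Add $p$ black and $p$ white monomers. Splitting the enlarged list in two ways gives
$$\mathcal C(O_1,\dots,O_n)\,c^{2p}=\prod_j\mathcal C\big(O_j,\mathcal N(O_j)\big)=c^{2p}\prod_j\omega(O_j).$$
This proves the formula for neutral lists.

In general, put $O=\bigcup_j(O_j+a_j)$ with $r$ large, and send the monomers $\mathcal N(O)$ to infinity and away from each other. The joint correlation stays positive, so $O$ is admissible by compactness. Apply the neutral formula to the two lists $(O,\mathcal N(O))$ and $(O_1,\dots,O_n,\mathcal N(O))$, which describe the same set of vertices. The factors involving the monomers cancel in the limit, leaving the asserted formula.

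Finally, the formula for the list $(O,\mathcal N(O))$ determines $\omega(O)$ from neutral correlations and $c$. This proves uniqueness. ∎
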